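\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\scp}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Large isoperimetric regions in higher rank]
{Convexity and Uniqueness of Large Isoperimetric Regions in Higher Rank:
Invariant Regions and Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G/K$ be a symmetric space of noncompact type of any rank $r\ge2$. We show
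that for every large volume there is exactly one $K$--invariant set of least
perimeter, and that this set is smooth and strictly convex. Its limit shape is
given by the logarithm of the first Dirichlet eigenfunction of a simplex. As an
application we solve the unrestricted isoperimetric problem for large volumes in
all products of rank one spaces, confirming John's convexity conjecture in that
case.
\end{abstract}

\maketitle

\section*{Introduction}

An isoperimetric region is a set of least perimeter among all sets of the same
volume. In a symmetric space of noncompact type such regions exist for every
volume, and the problem is to describe them. Whether they are unique up to
isometry is a question going back to W.-T.~Hsiang and W.-Y.~Hsiang \cite{HH}.
D.~John \cite{Jo} conjectured that they are convex. He introduced a
symmetrization along transvections and showed why it does not by itself yield
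convexity.

In rank one the isoperimetric regions are the geodesic balls. This is classical
for real hyperbolic space and was recently proved for the remaining spaces by
D.~Kalaj \cite{Ka}.

In higher rank geodesic spheres do not have constant mean curvature, and there is
no explicit candidate. Products of two factors were studied in \cite{HH}, where
symmetrization leads to an ordinary differential equation. For further work on
soap bubbles in symmetric spaces see \cite{Hs}. From rank three on, even the
regions invariant under the isotropy group are governed by a partial differential
equation. Their convexity is a problem of the same kind as Almgren's question on
drops in a convex potential. There G.~De~Philippis and M.~Goldman \cite{DG} proved
convexity when the volume is not prescribed.

Our goal is to prove convexity and uniqueness in arbitrary rank for large volumes.
The main step is a splitting of the perimeter which removes the volume constraint.

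\section{Main Results}

Let $X=G/K$ be a symmetric space of noncompact type, of dimension $n$ and rank
$r\ge2$. It may be reducible, with any scaling of its factors. We write $|E|$ for
volume and $P(E)$ for perimeter, and we identify sets that differ by a null set.
\emph{Invariant} means invariant under $K$.

\begin{mainthm}[\bf Invariant regions]\label{T1}
There is a number $V_0=V_0(X)$ such that for every $V\ge V_0$ exactly one set
$C_V$ has least perimeter among the invariant sets of volume $V$. It is compact
and geodesically convex, and its boundary is a smooth sphere with positive
principal curvatures.
\end{mainthm}

\begin{mainthm}[\bf Products]\label{T2}
Let $X$ be a product of $r\ge2$ rank one symmetric spaces of noncompact type. For
$V\ge V_0$ the isoperimetric regions of volume $V$ in $X$ are exactly the images
of $C_V$ under isometries. In particular they are smooth and strictly convex.
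\end{mainthm}

To describe $C_V$ we identify $X$ with its tangent space $\fp$ at the base point
by the exponential map. Let $\fa^+$ be an open Weyl chamber in a maximal flat
$\fa\subset\fp$. We regard roots as vectors, so that $\alpha(x)=\scp{\alpha}{x}$.
Sums and products over $\alpha$ run through the positive roots, whose
multiplicities are $m_\alpha$. Put
\[
 b=\sum m_\alpha\alpha\in\fa^+,\qquad \beta=|b|,\qquad \hat b=b/\beta,\qquad
 \ell(x)=\scp{b}{x},
\]
and let $x^\perp$ be the projection of $x\in\fa$ to $b^\perp\subset\fa$. The
cross section
\[
 S=\{z\in b^\perp \mid z+b/\beta^2\in\fa^+\}
\]
of the chamber is an open simplex containing $0$. Let $\Lambda$ be its first
Dirichlet eigenvalue and $\Phi>0$ the eigenfunction with $\max\Phi=1$.

\begin{mainthm}[\bf Limit shape]\label{T3}
Let $L_V$ be the maximum of $\ell$ on $C_V\cap\fa$. As $V\to\infty$ we have
$L_V=\log V+O(\log\log V)$ and
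\[
 \max\{\ell(x)\mid x\in C_V\cap\fa,\ x^\perp=L_Vz\}-L_V\ \longrightarrow\
 2\log\Phi(z)\quad\text{in }C^2_{\mathrm{loc}}(S).
\]
In particular $(\log V)^{-1}C_V\subset\fp$ converges in the Hausdorff distance to
$K\cdot\{x\in\overline{\fa^+}\mid\ell(x)\le1\}$.
\end{mainthm}

\begin{remark}
These results do not settle John's conjecture in full. If $X$ has an irreducible
factor of higher rank, we do not prove that isoperimetric regions are invariant up
to isometry. By Theorem~\ref{T1} this is all that is missing for large volumes.
Volumes below $V_0$ are not treated, and $V_0$ comes from a compactness argument.
The preprint \cite{Ka} is used only in Theorem~\ref{T2}, and only for factors
which are not real hyperbolic.
\end{remark}

The idea of the proof is the following. Let $C$ be an invariant convex body with
support function $h_C$ and constant mean curvature $H$, and let $a=P(C)/|C|-H$.
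We split the area integrand as
\[
 |\nu|=F(\nu)+a\,h_C(\nu).
\]
Optimal transport gives a sharp lower bound for the contribution of $h_C$, and
this bound absorbs the volume constraint. What remains is an anisotropic problem
with a convex potential and no constraint. We show that $C$ solves it as soon as
$F$ is elliptic, that is, as soon as all principal curvatures of $C\subset\fp$
exceed $a$. For large $V$ the number $a$ has order $(\log V)^{-3}$, while the
curvatures on the nearly flat face in Theorem~\ref{T3} have order at least
$(\log V)^{-2}$. A maximum principle carries enough of this gain to the rest of
the boundary.

In Section~\ref{S2} we express the invariant problem on $\fp$ and prove the
transport inequality. Section~\ref{S3} contains the criterion for minimality,
Theorem~\ref{crit}, which holds for every volume. The curvature estimate is the
subject of Section~\ref{S4}. In Section~\ref{S5} we construct $C_V$ by the
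continuity method and prove the three theorems.

\section{Invariant domains in symmetric spaces}\label{S2}

\subsection{Polar coordinates}

For the facts in this subsection see \cite{He}. The group $K$ acts orthogonally on
$\fp$ and fixes only the origin. Every orbit meets $\overline{\fa^+}$ exactly
once. The orbits are orthogonal to $\fa$ in both the euclidean and the Riemannian
metric, and these metrics agree on $\fa$. Points of $K\cdot\fa^+$ are called
\emph{generic}. The other points form a finite union of submanifolds of
codimension at least two. The Riemannian volume is $J\,dx$, where $J$ is smooth
and invariant, and $J=\prod(\sinh\alpha/\alpha)^{m_\alpha}$ on $\fa$.

Until Section~\ref{prod}, normals, shape operators and convexity refer to the
euclidean structure of $\fp$, unless we say otherwise. \emph{All integrals over
subsets and hypersurfaces of $\fp$ include the density $J$.} For invariant data
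such an integral equals, up to a fixed factor, the corresponding integral in
$\fa^+$ with density
\[
 \delta=\prod(2\sinh\alpha)^{m_\alpha}=e^{\ell}\prod(1-e^{-2\alpha})^{m_\alpha}.
\]
This density is log-concave and vanishes on the walls. The normal of an invariant
set is orthogonal to the orbits, so its Riemannian perimeter is
$P(E)=\int_{\partial^*E}1$. All sets considered have finite volume and finite
perimeter.

The divergence of the position field with respect to $J\,dx$ is the smooth
invariant function $U=n+\scp{\nabla\log J}{x}$. On $\fa$,
\[
 U=r+\sum m_\alpha\,\alpha\coth\alpha .
\]
Thus $U|_\fa$ has bounded gradient and bounded, positive definite Hessian, and
$\ell\le U\le\ell+n$ on $\fa^+$.

If $f$ is invariant, convex, and differentiable at $p\in\fa$, comparison with the
mirror image of $p$ in a wall gives
\begin{equation}\label{sign}
 \alpha(\nabla f(p))\,\alpha(p)\ge0,\qquad\text{and}\qquad
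 \alpha(\nabla f(p))=0\ \text{ if }\ \alpha(p)=0 .
\end{equation}

\subsection{Surface area calculations}

An \emph{oval} is an invariant convex body $C\subset\fp$ with smooth boundary and
positive principal curvatures. It contains $0$ in its interior. Its boundary point
with outer normal $p$ is $\nabla h_C(p)$, where $h_C$ is the support function. Let
$\varrho(C)$ be the largest principal radius of $C\cap\fa$. For a unit vector
$p\in\fa^+$ the remaining radii of $C$ are $\alpha(\nabla h_C(p))/\alpha(p)$. They
are at most $\varrho(C)$, because the argument for \eqref{sign} applies to the
convex function $\varrho(C)|p|-h_C(p)$ on $\fa$. So $\varrho(C)$ is also the
largest principal radius of $C$.

Let $F$ be the support function of an oval, and put
$P_F(E)=\int_{\partial^*E}F(\nu)$, where $\nu$ is the outer normal. The first
variation of $P_F$ is
$H_F=\Div_{\partial E}\nabla F(\nu)+\scp{\nabla\log J}{\nabla F(\nu)}$. At a point
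$x\in\fa^+$ of an invariant hypersurface $\Sigma$ this reads
\begin{equation}\label{HF}
 H_F=\tr\bigl(D^2F(\nu)A\bigr)+\sum m_\alpha\,\alpha(\nabla F(\nu))\coth\alpha(x),
\end{equation}
where $A$ is the shape operator of $\Sigma\cap\fa$ in $\fa$. The same formula
holds in the other chambers. On the boundary of an oval all terms are nonnegative
by \eqref{sign}.

For $F=|\cdot|$ we obtain the Riemannian mean curvature $H$. The Riemannian
principal curvatures are the eigenvalues of $A$ and the numbers
$\alpha(\nu)\coth\alpha(x)$. For an oval the latter are at least the euclidean
principal curvatures $\alpha(\nu)/\alpha(x)$. Hence an oval has positive principal
curvatures in the Hadamard manifold $X$, and so it is geodesically convex.

For $F=h_C$ we have $\nabla F(\nu)=x$ on $\partial C$. Therefore
\begin{equation}\label{self}
 H_{h_C}=U-1\ \text{ on }\partial C,\qquad P_{h_C}(C)=\int_CU .
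\end{equation}

Finally, let $C'$ be an oval and $N$ either a compact shell around $C'$ which is
smoothly foliated by boundaries of ovals, or the exterior of a ball $C'$ foliated
by concentric spheres. The field $\nabla F(\nu)$ formed with the normal of the
leaves has weighted divergence $H_F$, and $\scp{\nabla F(\nu)}{\cdot}\le F$. For
$E\subset C'\cup N$ the divergence theorem gives
\begin{equation}\label{cut}
 P_F(E)-P_F(E\cap C')\ge\int_{E\setminus C'}H_F .
\end{equation}

\subsection{A Wulff inequality}

The next lemma adapts Gromov's transport proof of the Wulff inequality, compare
\cite{FMP}. For related inequalities with homogeneous weights on convex cones see
\cite{CRS}.

\begin{lemma}\label{wulff}
If $C$ is an oval and $E$ is an invariant set with $|E|>0$, then
\[
 P_{h_C}(E)\ge\int_EU+|E|\log\frac{|C|}{|E|}.
\]
\end{lemma}

\begin{proof}
By truncation we may assume that $E$ is bounded. Let $\nabla\psi$ be the Brenier
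map \cite{Br} from the normalized volume of $E$ to that of $C$. By uniqueness it
is equivariant. So we may take $\psi$ convex and invariant on all of $\fp$, with
$\nabla\psi\in C$. At almost every $x\in E$ the function $\psi$ is twice
differentiable and the Jacobian equation holds \cite{Mc}.

Take such an $x$ in $\fa^+$ and put $y=\nabla\psi(x)\in\fa$. The Hessian of $\psi$
consists of a block $Q\ge0$ on $\fa$ and of the eigenvalues $\alpha(y)/\alpha(x)$
with multiplicities $m_\alpha$. Hence $y\in\fa^+$ and
$\det Q\cdot\delta(y)/\delta(x)=|C|/|E|$. By $\tr Q\ge r+\log\det Q$ and the
concavity of $\log\delta$,
\begin{align*}
 \tr D^2\psi+\scp{\nabla\log J}{\nabla\psi}
 &=\tr Q+\scp{\nabla\log\delta(x)}{y}\\
 &\ge U(x)+\log\det Q+\log\frac{\delta(y)}{\delta(x)}
 =U(x)+\log\frac{|C|}{|E|}.
\end{align*}
For a mollification of $\psi$ the integral of the left side over $E$ is at most
$P_{h_C}(E)$, since the gradient still lies in $C$. Fatou's lemma concludes the
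proof.
\end{proof}

\section{Analytic properties of the variational problem}\label{S3}

\subsection{The functional and its Euler--Lagrange equation}

A pair $(g,a)$ is \emph{admissible} if $0\le a\le\frac12$, the function $g$ is
smooth and invariant, $g|_\fa$ is convex, and $(g+aU)|_\fa$ has positive definite
Hessian. Then $g\ge g(0)$, and $g+aU\to\infty$ at infinity. For invariant sets of
positive volume put
\[
 \mu(E)=\frac{P(E)+\int_Eg}{|E|},\qquad \cF(E)=\mu(E)+a\log|E| .
\]
We are interested in $g=0$. The potential is needed for the continuity method. The
first variation of $\cF$ with normal speed $f$ is
$|E|^{-1}\int_{\partial E}(H+g+a-\mu(E))f$. So we call an oval $C$
\emph{critical} if
\begin{equation}\label{EL}
 H+g+a=\mu(C)\quad\text{on }\partial C .
\end{equation}

\begin{theorem}\label{crit}
Let $(g,a)$ be admissible and let $C$ be a critical oval with $a\varrho(C)<1$.
Then $C$ is the only minimizer of $\cF$ among invariant sets. The second variation
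of $\cF$ at $C$ is positive on all nonzero invariant normal variations.
\end{theorem}

The hypothesis says that $F=|\cdot|-ah_C$ is the support function of an oval.
Define
\[
 \gamma=g+aU-\mu(C),\qquad \cG(E)=P_F(E)+\int_E\gamma .
\]
From \eqref{self} and \eqref{EL} we get
\begin{equation}\label{GC}
 H_F+\gamma=0\ \text{ on }\partial C,\qquad \cG(C)=0 .
\end{equation}
Since $P=P_F+aP_{h_C}$, Lemma~\ref{wulff} gives
\begin{equation}\label{FG}
 \cF(E)-\cF(C)\ge\cG(E)/|E| .
\end{equation}
It remains to study $\cG$, which involves no volume constraint.

\subsection{The unconstrained problem}

On a hypersurface with $H_F+\gamma=0$ let $-\cL f$ be the derivative of
$H_F+\gamma$ under a variation with normal speed $f$. The Jacobi operator $\cL$ is
$J^{-1}\Div(J\,D^2F(\nu)\nabla\,\cdot\,)$ plus a term of order zero, and the
second variation of $\cG$ is $-\int f\cL f$. The next two lemmas adapt the
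two-point function argument of De~Philippis and Goldman \cite{DG}.

\begin{lemma}\label{sub}
Let $\Sigma$ be a smooth invariant hypersurface with $H_F+\gamma=0$, and let
$w=h_C(\nu)-\scp{x}{\nu}$. Then $\cL w>0$ at all generic points of $\Sigma$ where
$w\ne0$.
\end{lemma}

\begin{proof}
Put $y=\nabla h_C(\nu(x))\in\partial C$. The deformation $x_s=x+s(y-x)$ has normal
speed $w$ and does not change the normal. Fix $x\in\fa^+$ with $w\neq0$. We claim
that the derivative at $s=0$ of each term of \eqref{HF}, and of $\gamma$, is at
most its value for $\partial C$ at $y$ minus its value for $\Sigma$ at $x$.

Let $B>0$ be the shape operator of $\partial C\cap\fa$ at $y$. The derivative of
$A$ is $A-AB^{-1}A$. This is at most $B-A$, since $(A-B)B^{-1}(A-B)\ge0$.

Now consider a root. The numbers $\alpha(\nu)$, $\alpha(y)$ and
$\alpha(\nabla F(\nu))$ have the same sign. If it is positive, the claim is the
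convexity of $\coth$ on $(0,\infty)$. If it is negative, the derivative
$-\alpha(\nabla F(\nu))\,\alpha(y-x)/\sinh^2\alpha(x)$ is negative, while the
difference of the two values is positive. If $\alpha(\nu)=0$, the term vanishes
along the deformation, and its value at $y$, understood as a limit, is
nonnegative.

For $\gamma$ the claim holds strictly, because $y\ne x$ and $\gamma|_\fa$ is
strictly convex. Summing and using \eqref{GC} we obtain $-\cL w<0$.
\end{proof}

\begin{lemma}\label{contain}
Let $E$ be a bounded invariant set of positive volume which minimizes $\cG$ among
the invariant subsets of an invariant neighbourhood of its closure. Then
$C\subset E$, and $\partial E$ is smooth.
\end{lemma}

\begin{proof}
Average the characteristic function of an arbitrary competitor over $K$ and apply
the coarea formula. This shows that $E$ minimizes among all subsets of the
neighbourhood. Locally the volume term is the flux of a small vector field, so
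$\partial E$ locally minimizes a smooth elliptic parametric integral. By
\cite{SSA} it is smooth outside a closed set of vanishing $(n-3)$--dimensional
Hausdorff measure. Together with the upper density bound for minimizers this
yields cutoff functions $0\le\eta_k\le1$, compactly supported in the smooth part,
with $\eta_k\to1$ almost everywhere and $\int_{\partial E}|\nabla\eta_k|^2\to0$.

The function $w$ of Lemma~\ref{sub} is bounded. Stability, tested with
$\eta_kw_+$, gives
\[
 \int_{\partial E}\eta_k^2\,w_+\cL w\le
 \int_{\partial E}w_+^2\,D^2F(\nu)(\nabla\eta_k,\nabla\eta_k)\longrightarrow0 .
\]
By Lemma~\ref{sub} we get $w\le0$, that is, $\scp{x}{\nu}\ge h_C(\nu)$. Hence
$\partial E$ misses the interior of $C$, and $\scp{x-z}{\nu}\ge0$ for all
$z\in C$. So $E$ is star-shaped with respect to every point of $C$. It therefore
contains $C$ and has Lipschitz boundary. A minimizing Lipschitz graph is smooth by
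the De~Giorgi--Nash and Schauder estimates.
\end{proof}

Let $\varphi>0$ be the first eigenfunction of $\cL$ on $\partial C$, with
$\cL\varphi=-\theta\varphi$. It is invariant. We regard it as a function of the
normal and extend it homogeneously of degree one. Put $\psi_s=h_C+s\varphi$. At a
unit vector $p$ where $D^2\psi_s$ is positive on $p^\perp$, the map $\nabla\psi_s$
locally parametrizes a hypersurface. Let $\cH_s(p)$ be the value of $H_F+\gamma$
on it. For $p\in\fa^+$ we have $\nabla\psi_s(p)\in\fa^+$ and
\[
 \cH_s=\tr_{\fa\cap p^\perp}\bigl(D^2F\,(D^2\psi_s)^{-1}\bigr)
 +\sum m_\alpha\,\alpha(\nabla F)\coth\alpha(\nabla\psi_s)+\gamma(\nabla\psi_s).
\]
This is strictly convex in $s$. At $s=0$ it vanishes and has derivative
$\theta\varphi$. Therefore, wherever $\cH_s$ is defined,
\begin{equation}\label{conv}
 \cH_s\ge s\theta\varphi,
\end{equation}
and the inequality is strict at generic points if $s\ne0$.

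\begin{lemma}\label{Gmin}
We have $\theta>0$. Moreover $\cG(E)>0$ for every invariant set $E\ne C$ of
positive volume.
\end{lemma}

\begin{proof}
Suppose $\theta\le0$. For small $\varepsilon$ the functions $\psi_s$ with
$-\varepsilon\le s\le0$ are support functions of ovals $C_s$. Their boundaries
foliate a shell in which $H_F+\gamma>0$ almost everywhere, by \eqref{conv}. By
\eqref{cut} we have $\cG(C_{-\varepsilon})<\cG(C)=0$. So a minimizer $E$ of $\cG$
among the invariant subsets of $C$ has positive volume. Again by \eqref{cut} it
lies in $C_{-\varepsilon}$. This contradicts Lemma~\ref{contain}.

Outside a large ball $\gamma>0$. By \eqref{cut}, removing the part of a set
outside this ball decreases $\cG$, strictly unless that part is null. So $\cG$
attains its minimum among invariant sets, and all minimizers are bounded. As
$\cG(C)=\cG(\emptyset)=0$, it suffices to show that a minimizer $E$ of positive
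volume equals $C$.

By Lemma~\ref{contain}, $E$ is smooth and contains $C$. Let $h_E$ be the support
function of its convex hull. If $E\ne C$, then $(h_E-h_C)/\varphi$ has a maximum
$s>0$ at some unit vector $\nu$. Choose $x\in\partial E$ with
$\scp{x}{\nu}=h_E(\nu)$. The function $\psi_s(p)-\scp{x'}{p}$ of
$(x',p)\in\partial E\times\fp$ is nonnegative and vanishes at $(x,\nu)$. Hence
$x=\nabla\psi_s(\nu)$, and the shape operator $A_E$ of $\partial E$ at $x$
satisfies
\[
 D^2\psi_s(v,v)-2\scp{u}{v}+\scp{A_Eu}{u}\ge0\qquad\text{for all }u,v\perp\nu .
\]
Thus $D^2\psi_s>0$ on $\nu^\perp$ and $A_E\ge(D^2\psi_s)^{-1}$. We arrive at the
contradiction $0=(H_F+\gamma)(x)\ge\cH_s(\nu)\ge s\theta\varphi(\nu)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit}]
The first assertion follows from \eqref{FG} and Lemma~\ref{Gmin}. Both sides of
\eqref{FG} vanish at $C$ together with their first variations. So the second
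variation of $\cF$ with invariant speed $f$ is at least
$\theta|C|^{-1}\int_{\partial C}f^2$.
\end{proof}

\subsection{Deformation of critical ovals}

Let $C$ be an oval minimizing $\cF$ and let $B_1$ be the unit ball.
Lemma~\ref{wulff} for the oval $B_1$ gives $\mu(C)\ge g(0)+\log|B_1|-\log|C|$.
Together with $\cF(C)\le\cF(B_1)$ and \eqref{EL} this yields
\begin{equation}\label{mub}
 (1-a)\mu(C)\le\cF(B_1)-a\bigl(g(0)+\log|B_1|\bigr),\qquad H\le\mu(C)-g(0).
\end{equation}
The bound on $H$ bounds the principal curvatures of $C$ from above. By Blaschke's
rolling theorem $C$ contains a ball of controlled radius. Averaging over $K$, we
may center this ball at $0$.

\begin{lemma}\label{deform}
Let $(g_t,a_t)$, $0\le t\le1$, be the line segment between two admissible pairs.
Let $T$ be the set of those $t$ for which there is a critical oval $C_t$ with
$a_t\varrho(C_t)<1$.
\begin{enumerate}
\item $T$ is open in $[0,1]$, and $C_t$ is unique and continuous in $t\in T$.
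\item The $C_t$ have uniformly bounded mean curvature and lie between two fixed
balls around $0$.
\item If $T\neq\emptyset$, $\sup_T\varrho(C_t)<\infty$ and
$\sup_Ta_t\varrho(C_t)<1$, then $T=[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{crit} the oval $C_t$ is the unique minimizer of $\cF$. The
linearization of \eqref{EL} on invariant normal graphs over $\partial C_t$ is an
elliptic operator plus an operator of rank at most one, so it is Fredholm of index
zero. Its quadratic form is $|C_t|$ times the second variation of $\cF$, so it is
injective. The implicit function theorem gives (1).

The mean curvature and the inner ball are controlled by \eqref{mub}. By \eqref{GC}
we have $g_t+a_tU\le\mu(C_t)$ on $\partial C_t$, which gives the outer ball. This
proves (2).

By (2) and the Schauder estimates the boundaries $\partial C_t$ are precompact in
$C^\infty$. Under the hypotheses of (3) every limit is a critical oval with
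$a\varrho<1$. So $T$ is closed.
\end{proof}

\section{The curvature estimate}\label{S4}

The purpose of this section is to bound $\varrho(C)$ for the admissible pairs
\begin{equation}\label{pairs}
 (g,a)=\bigl((1-t)cU,\ tc\bigr),\qquad 0\le t\le1,\quad 0<c\le\tfrac12 .
\end{equation}

\subsection{A maximum principle for the principal radii}

Let $C$ be an oval with $H+g$ constant on $\partial C$, where $g$ is smooth and
invariant. Let $h=h_C|_\fa$. On the unit sphere of $\fa$ the principal radii of
$C\cap\fa$ are the eigenvalues of $R=\nabla^2h+h\,\mathrm{id}$. We differentiate
the equation twice, as is customary for curvature equations in terms of the
support function, see for example \cite{GM}.

Let $M$ be the maximum of $h(p)R_p(e,e)$ over orthonormal pairs $p,e\in\fa$. It is
attained at a pair $(\nu,e)$ with $\nu\in\overline{\fa^+}$. Put $x=\nabla h(\nu)$.

\begin{lemma}\label{maxp}
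If $M|\alpha|^2\ge3+\alpha(x)$ for all positive roots, then
\[
 \frac{M}{h(\nu)^2}\Bigl(H(x)-\ell(\nu)-\scp{\nabla g(x)}{x}\Bigr)
 +\frac{M^2}{h(\nu)^2}\,D^2g(x)(e,e)\le H(x).
\]
\end{lemma}

\begin{proof}
Let $\rho=\rho_1\ge\dots\ge\rho_{r-1}$ be the eigenvalues of $R_\nu$, with
eigenvectors $e=e_1,\dots,e_{r-1}$. Then $\rho=M/h(\nu)$. For all $p\ne0$ and $v$
in $\fa$,
\begin{equation}\label{touch}
 D^2h(p)(v,v)\le\frac{M}{h(p)}\Bigl(|v|^2-\frac{\scp{v}{p}^2}{|p|^2}\Bigr).
\end{equation}
Equality holds if $p=\nu$ and $v$ lies in the eigenspace of $\rho$.

Primes denote derivatives at $s=0$ along $p=\nu\cos s+e\sin s$. For the point
$x=\nabla h(p)$ we have $x'=\rho e$. The first order condition in \eqref{touch}
gives $x''=-(\rho/h)x$. Hence
\begin{equation}\label{g2}
 g(x)''=\rho^2D^2g(e,e)-\frac\rho h\scp{\nabla g}{x}.
\end{equation}
We have $H=\tr R^{-1}+\sum m_\alpha f_\alpha$ with
$f_\alpha=\alpha(p)\coth\alpha(x)$. We shall show that
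\begin{equation}\label{two}
 (\tr R^{-1})''\ge\Bigl(\frac\rho h-1\Bigr)\tr R^{-1},\qquad
 f_\alpha''\ge\frac\rho h\bigl(f_\alpha-\alpha(\nu)\bigr)-f_\alpha .
\end{equation}
Since $(H+g)''=0$, the lemma follows from \eqref{g2} and \eqref{two}.

\emph{The trace.} The tensor $\nabla R$ is symmetric, and
$R_{ii;11}=R_{11;ii}+\rho_i-\rho$. At the maximum we have
$R_{11;i}=-\rho h_i/h$ and $R_{11;ii}\le(M/h)_{;ii}$. As $h_{;ii}=\rho_i-h$, this
gives
\[
 R_{ii;11}\le\rho_i\Bigl(1-\frac\rho h\Bigr)+\frac{2\rho h_i^2}{h^2}.
\]
Insert this into
\[
 (\tr R^{-1})''=-\sum_i\frac{R_{ii;11}}{\rho_i^2}
 +2\sum_{i,j}\frac{R_{ij;1}^2}{\rho_i^2\rho_j}.
\]
The summands with $j=1$ cancel the terms containing $h_i^2$, and the others are
nonnegative. This proves the first inequality in \eqref{two}.

\emph{Roots with $\alpha(\nu)>0$.} Put $u=\alpha/|\alpha|$ and $\tau=\alpha(x)>0$.
Direct differentiation gives
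\[
 f_\alpha''=-f_\alpha+\frac\rho h\,\frac{\alpha(\nu)\,\tau}{\sinh^2\tau}
 +\frac{2\rho\,\alpha(e)^2}{\sinh^2\tau}\,(\rho f_\alpha-1).
\]
As $\tau/\sinh^2\tau\ge\coth\tau-1$, it suffices to prove $\rho f_\alpha\ge1$. On
the segment from $\nu-\scp{\nu}{u}u$ to $\nu$ the derivative $\partial_uh$ lies
between $0$ and $\scp{x}{u}$, and $h\,\partial_uh$ vanishes at the initial point.
By \eqref{touch} we have $\partial_u(h\,\partial_uh)\le M+\scp{x}{u}^2$ on this
segment. Integration yields $h\tau\le(M+\tau^2/|\alpha|^2)\,\alpha(\nu)$.
Therefore
\[
 \rho f_\alpha\ge\frac{\tau\coth\tau}{1+\tau^2/(M|\alpha|^2)}\ge1,
\]
by the hypothesis and the elementary inequality
$\tau\coth\tau\ge1+\tau^2/(3+\tau)$.

\emph{Roots with $\alpha(\nu)=0$.} Again let $u=\alpha/|\alpha|$, and write
$v_s=v-(1-s)\scp{v}{u}u$ for $v\in\fa$. Near $\nu$ we have
$f_\alpha=\alpha(x)\coth\alpha(x)/q(p)$, where
\[
 q(p)=\frac{\alpha(\nabla h(p))}{\alpha(p)}=\int_0^1\partial_u^2h(p_s)\,ds
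\]
is smooth, positive, and homogeneous of degree $-1$. The eigenspace of $\rho$ is
preserved by the reflection in the wall, so it contains all $e_s$. At $\nu$ we
have $\partial_uh=0$ and $\partial_u^2h=q$. The second order condition in
\eqref{touch}, in the direction $u$, gives
$D^4h(u,u,e_s,e_s)\le-(\rho q/h)|e_s|^2$. Hence
\[
 q''=q+\int_0^1D^4h(u,u,e_s,e_s)\,ds\le q-\frac{\rho q}{h}\bigl(1-\scp{e}{u}^2\bigr).
\]
Using $(1/q)''\ge-q''/q^2$ and $\tau\coth\tau=1+\tau^2/3+O(\tau^4)$ we obtain
\[
 f_\alpha''\ge f_\alpha\Bigl(\frac\rho h-1+
 \frac\rho h\scp{e}{u}^2\bigl(\tfrac23M|\alpha|^2-1\bigr)\Bigr)
 \ge\Bigl(\frac\rho h-1\Bigr)f_\alpha .\qedhere
\]
\end{proof}

\subsection{Preliminary estimates}

In this subsection we consider a sequence of pairs \eqref{pairs} with $c\to0$ and
arbitrary $t$, and a sequence of ovals $C$ minimizing $\cF$ among invariant sets.
We omit the index of the sequence. Put
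\[
 \lambda=c^{-1/3},\qquad L=\max_{C\cap\fa}\ell,\qquad s_*=(4\Lambda/\beta)^{1/3}.
\]
The number $s_*$ is the only minimum point of $s+2\Lambda/(\beta s^2)$ on
$(0,\infty)$, and the minimum is $\frac32s_*$.

The divergence theorem in $\fa^+$ for the constant field $\hat b$ gives, for
invariant $E$,
\begin{equation}\label{exc}
 P(E)-\beta|E|=\frac12\int_{\partial^*E}|\nu-\hat b|^2+\int_E\omega,\qquad
 \omega=\sum m_\alpha\,\alpha(\hat b)(\coth\alpha-1)>0 .
\end{equation}
Here and below, functions on $\fa^+$ are extended invariantly.

\begin{lemma}\label{energy}
Both $\log|C|$ and the mean value of $\ell$ on $C$ equal $L+O(\log(L+2))$. The
numbers $D=\lambda^2(P(C)/|C|-\beta)\ge0$ satisfy
\[
 \limsup\,(D+L/\lambda)\le\tfrac32s_* .
\]
\end{lemma}

\begin{proof}
By \eqref{mub} the mean curvatures are uniformly bounded and $C$ contains a fixed
ball $B_\varepsilon$. Let $x_*\in C\cap\overline{\fa^+}$ satisfy $\ell(x_*)=L$, and
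put $x'=Lx_*/(L+1)$. Then $C$ contains $x'+B_{\varepsilon/(L+1)}$. Since
$\delta(x'+y)\ge e^{\ell(x')}\delta(y)$ for $y\in\fa^+$, we get
$|C|\ge\mathrm{const}\cdot e^L(L+1)^{-n}$. On the other hand
$|\{\ell\le L'\}|=O(e^{L'}(L'+1)^r)$ for $L'\ge0$. These two bounds imply the
first assertion. It follows that
\begin{equation}\label{FC}
 \cF(C)=\beta+\lambda^{-2}D+cL+O(c\log(L+2)).
\end{equation}

For an upper bound let $0\ne\phi\in C_c^\infty(S)$ with $|\phi|\le1$, let
$L'=s_*\lambda$, and let $E$ be the invariant set with
\[
 E\cap\fa^+=\{x\in\fa^+\mid e^{\ell(x)}<e^{L'}\phi(x^\perp/L')^2\}.
\]
On $E\cap\fa^+$ every root satisfies
$\alpha\ge\varepsilon'L'-\mathrm{const}\cdot(L'-\ell)$ for some $\varepsilon'>0$.
Hence $|E|^{-1}\int_E\omega$ is exponentially small in $L'$. Moreover, up to the
fixed factor of integration,
\[
 |E|=(1+o(1))\,\beta^{-1}e^{L'}(L')^{r-1}\int_S\phi^2\,dz .
\]
In $\fa^+$ the boundary of $E$ is a graph over $b^\perp$ with slope
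$m=2|\nabla\phi|/(\beta L'|\phi|)$. The boundary term in \eqref{exc} is the
integral of $(\sqrt{1+m^2}-1)\delta\le\frac12m^2e^{L'}\phi^2$ over the base of this
graph. Altogether
\[
 \cF(E)\le\beta+\lambda^{-2}\Bigl(\frac{2\int_S|\nabla\phi|^2dz}
 {\beta s_*^2\int_S\phi^2dz}+s_*+o(1)\Bigr).
\]
We compare this with \eqref{FC} and let the Rayleigh quotient tend to $\Lambda$.
\end{proof}

We describe the top of $C\cap\fa$ by the convex function
\[
 v(z)=L-\max\{\ell(x)\mid x\in C\cap\fa,\ x^\perp=\lambda z\},
\]
whose minimum is $0$.

\begin{proposition}\label{shape}
We have $L/\lambda\to s_*$, and $v\to-2\log\Phi(\cdot/s_*)$ in
$C^2_{\mathrm{loc}}(s_*S)$.
\end{proposition}

\begin{proof}
It suffices to prove this along a subsequence. So assume $L/\lambda\to s$ and
$D\to D_\infty$.

\emph{Step 1.} Push the normalized volume of $C$ forward from $\fa^+$ to $b^\perp$
by $x\mapsto x^\perp/\lambda$. The resulting probability density $\sigma$ is
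supported in $(L/\lambda)\overline S$. It is log-concave by Pr\'ekopa's theorem.

Let $\xi$ be a smooth vector field on $b^\perp$ with $|\xi|\le1$, regarded as a
function of $x^\perp/\lambda$. Apply the divergence theorem in $\fa^+$ to
$\lambda\xi$ and to $|\xi|^2\hat b$. Using $|\nabla\log\delta-b|=O(\omega)$ and
\eqref{exc} we find, uniformly in $\xi$,
\begin{align*}
 \int\sigma\Div\xi\,dz&=\frac{\lambda}{|C|}\int_{\partial C}\scp{\xi}{\nu-\hat b}
 +O(\lambda^{-1}),\\
 \frac1{|C|}\int_{\partial C}|\xi|^2&=\beta\int\sigma|\xi|^2\,dz+O(\lambda^{-2}).
\end{align*}
By the Cauchy--Schwarz inequality and \eqref{exc},
\[
 \int\sigma\Div\xi\,dz\le\Bigl(2\beta D\int\sigma|\xi|^2\,dz\Bigr)^{1/2}
 +O(\lambda^{-1}).
\]
So the densities are bounded in $BV(b^\perp)$, and a subsequence converges in
$L^1$ to a probability density $\sigma_\infty$ supported in $s\overline S$. In
particular $s>0$. The limit of the last inequality shows that
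$\sqrt{\sigma_\infty}\in W^{1,2}(b^\perp)$, with
$4\int|\nabla\sqrt{\sigma_\infty}|^2dz\le2\beta D_\infty$. Hence
$\sqrt{\sigma_\infty}\in W_0^{1,2}(sS)$ and $D_\infty\ge2\Lambda/(\beta s^2)$.
Lemma~\ref{energy} now forces $s=s_*$ and equality. So $\sigma_\infty$ is a
multiple of $\Phi(\cdot/s_*)^2$. By log-concavity the convergence is locally
uniform in $s_*S$.

\emph{Step 2.} All statements in the rest of the proof hold locally uniformly in
$s_*S$. By Lemma~\ref{energy} we have $\int v\sigma\,dz=O(\log\lambda)$. Since $v$
is convex and nonnegative, $v=O(\log\lambda)$. At the top point
$x=\lambda z+(L-v(z))b/\beta^2$ all positive roots are therefore at least a
positive multiple of $\lambda$. Integrating $\delta$ along the segment below this
point shows that $\sigma=(1+o(1))\,\mathrm{const}\cdot e^{-v}$, where the constant
depends on $C$. Thus $v$ converges to $-2\log\Phi(\cdot/s_*)$ up to additive
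constants. These tend to zero, because both convex functions have minimum $0$ and
the limit tends to infinity at the boundary.

\emph{Step 3.} Put $N=(1+|\nabla v|^2/(\beta\lambda)^2)^{1/2}$. At the top point
\begin{equation}\label{graph}
 \nu=\frac1N\Bigl(\hat b+\frac{\nabla v}{\beta\lambda}\Bigr),\qquad
 \tr A=\frac1{\beta\lambda^2}\Div\frac{\nabla v}{N}.
\end{equation}
So \eqref{EL} takes the form
\[
 \Div\frac{\nabla v}{N}=k+\frac{|\nabla v|^2}{N(N+1)}
 +\frac{(1-t)\beta}{\lambda}\,v+\eta(z,v,\nabla v).
\]
Here $k$ is a constant, and $\eta$ and its first derivatives are exponentially
small in $\lambda$. By convexity $\nabla v$ is bounded. Integration against a test
function shows that $k$ is bounded. As $D^2v\ge0$, the equation now bounds $D^2v$.
The Schauder estimates give a H\"older bound for $D^2v$, and the convergence in
$C^2$ follows.
\end{proof}

\subsection{The final estimate}

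\begin{proposition}\label{curv}
There is a number $c_0\in(0,\frac12]$ with the following property. If $c\le c_0$,
$t\in[0,1]$, and the oval $C$ minimizes $\cF$ for the pair \eqref{pairs}, then
$c\varrho(C)\le\frac12$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence as above with $\varrho(C)>\lambda^3/2$. By
Proposition~\ref{shape} the oval $C$ has diameter $O(\lambda)$ and contains a point
$(L-O(1))b/\beta^2$. The convex hull of $K\cdot b$ is a neighbourhood of $0$,
because $b$ has a nonzero component in every irreducible factor. So on the unit
sphere $h_C$ lies between two positive multiples of $\lambda$. Hence
$M\ge\varepsilon\lambda^4$ for some $\varepsilon>0$, and Lemma~\ref{maxp} applies.

At the maximum point $x$ with normal $\nu$ the lemma gives
\[
 H-\ell(\nu)-\scp{\nabla g}{x}\le Hh^2/M=O(\lambda^{-2}).
\]
We have $\scp{\nabla g}{x}=O(c\lambda)=O(\lambda^{-2})$. Also
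$H=\mu(C)-a-g\ge\beta-O(\lambda^{-2})$, since $\mu(C)\ge\beta$ by \eqref{exc}.
Therefore
\[
 \tfrac12\beta\,|\nu-\hat b|^2=\beta-\ell(\nu)=O(\lambda^{-2}).
\]
So $\nu$ is a positive multiple of $\hat b+p/(\beta\lambda)$ with $p\in b^\perp$
bounded. The limit of $v$ tends to infinity at the boundary of $s_*S$. Hence
$\nabla v(z)=p$ has a solution $z$ in a fixed compact subset of $s_*S$. By
\eqref{graph} and strict convexity, $x$ is the top point over $z$.

By a theorem of Andrews and Clutterbuck \cite[Theorem~1.5]{AC}, the first
Dirichlet eigenfunction of a bounded convex domain of diameter $d$ satisfies
$-D^2\log\Phi\ge\pi^2/d^2$. So Proposition~\ref{shape} bounds $D^2v(z)$ from below
by a positive constant. The principal radii of $C\cap\fa$ at $x$ are then
$O(\lambda^2)$. This gives $M=O(\lambda^3)$, a contradiction.
\end{proof}

\section{Application to the isoperimetric problem}\label{S5}

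\subsection{Invariant regions}

\begin{proof}[Proof of Theorems~\ref{T1} and~\ref{T3}]
Fix $c\le c_0$. We start from a pair with an explicit critical oval. Let
$g_0=k|x|^2-U/\varepsilon$, and let $\bar m<\varepsilon^2$ be the mean value of
$|x|^2$ on the ball $B_\varepsilon$. By \eqref{self} we have
$H+g_0=k\varepsilon^2-1/\varepsilon$ on $\partial B_\varepsilon$, and
$\mu(B_\varepsilon)=k\bar m$. So $B_\varepsilon$ is critical for $(g_0,0)$ if
\[
 k=\frac1{\varepsilon(\varepsilon^2-\bar m)}\ge\varepsilon^{-3}.
\]
Since $D^2U$ is bounded on $\fa$, this pair is admissible for small $\varepsilon$.

We first follow the segment from $(g_0,0)$ to $(cU,0)$. By Lemma~\ref{deform}(2)
the ovals stay between two fixed balls, on which the Hessians of the potentials
along $\fa$ are uniformly positive. Lemma~\ref{maxp} therefore bounds $M$, and
hence $\varrho$. By Lemma~\ref{deform}(3) there is a critical oval for $(cU,0)$.

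Next we follow the segment \eqref{pairs} from $(cU,0)$ to $(0,c)$. By
Theorem~\ref{crit} and Proposition~\ref{curv} we have $c\varrho(C_t)\le\frac12$
for all $t\in T$. So Lemma~\ref{deform}(3) yields a critical oval $C(c)$ for
$(0,c)$ with $c\varrho\le\frac12$. Theorem~\ref{crit} now gives
\begin{equation}\label{sharp}
 \frac{P(E)}{|E|}\ge\frac{P(C(c))}{|C(c)|}+c\log\frac{|C(c)|}{|E|}
\end{equation}
for all invariant sets $E$ of positive volume, with equality only for $E=C(c)$. In
particular $C(c)$ is the only invariant set of least perimeter with its volume.

By Lemma~\ref{deform}(1) this volume is continuous in $c\in(0,c_0]$. By
Lemma~\ref{energy} and Proposition~\ref{shape} it tends to infinity as $c\to0$. So
it takes every value $V\ge V_0:=|C(c_0)|$. We saw in Section~\ref{S2} that ovals
are geodesically convex and have positive Riemannian principal curvatures. This
proves Theorem~\ref{T1}.

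As $V\to\infty$ the corresponding $c$ tends to zero. Theorem~\ref{T3} follows from
Lemma~\ref{energy} and Proposition~\ref{shape} with $t=1$.
\end{proof}

\subsection{Products of rank one spaces}\label{prod}

In this subsection all notions are Riemannian. Let $X=X_1\times\dots\times X_r$
with factors of rank one. In each $X_i$ the sets of least perimeter for a given
volume are exactly the geodesic balls \cite[Theorem~1.1]{Ka}. The Schwarz
symmetrization $S_i$ replaces every slice parallel to $X_i$ by the ball of the
same volume around the base point. It preserves volume, and it does not increase
perimeter because these balls are isoperimetric, see \cite{MHH}. We need the case
of equality when the result is an oval.

\begin{lemma}\label{equal}
Let $C$ be an oval. If $S_iE=C$ and $P(E)=P(C)$, then $E$ is the image of $C$
under an isometry of the factor $X_i$.
\end{lemma}

\begin{proof}
Write $X=X_i\times Y$, and let $\Omega\subset Y$ be the projection of the interior
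of $C$. This is a connected open set. Over $y\in\Omega$ the slice of $C$ is a ball
whose radius $R(y)$ is smooth and positive. Let $v(y)$ and $A(y)$ be its volume
and perimeter, and put $N=(1+|\nabla R|^2)^{1/2}$. Then $\nabla v=A\nabla R$ and
$P(C)=\int_\Omega AN$.

Let $(\nu',\nu'')$ be the outer normal of $E$ and let $E_y$ be its slices. We use
the slicing formula $\int_{\partial^*E}f|\nu'|=\int_Y\int_{\partial^*E_y}f$ and the
identity $\int_{\partial^*E}\scp{\nu''}{\xi}=-\int_\Omega\scp{\nabla v}{\xi}$ for
vector fields $\xi$ with compact support in $\Omega$. For a cutoff function
$0\le\chi\le1$ on $\Omega$ they give
\begin{align*}
 \int_{\partial^*E}\chi
 &\ge\int_{\partial^*E}\frac\chi N\bigl(|\nu'|-\scp{\nu''}{\nabla R}\bigr)\\
 &=\int_\Omega\frac\chi N\bigl(P(E_y)+A|\nabla R|^2\bigr)\ge\int_\Omega\chi AN .
\end{align*}
Let $\chi$ increase to $1$. Since $P(E)=P(C)$, both inequalities are equalities.
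So almost every $E_y$ is a ball of radius $R(y)$ with some center $z(y)$, and
$\nu''=-|\nu'|\nabla R$ almost everywhere over $\Omega$.

Let $f$ be a bounded harmonic function on $X_i$. By the mean value property and
the divergence theorem for the field $f\xi$,
\[
 \int_\Omega f(z)\,v\Div\xi=\int_{\partial^*E}f\scp{\nu''}{\xi}
 =-\int_\Omega f(z)\scp{\nabla v}{\xi}.
\]
Thus $\int_\Omega f(z)\Div(v\xi)=0$ for all $\xi$, and $f\circ z$ is constant
almost everywhere. Countably many bounded harmonic functions separate the points
of $X_i$. Hence $z$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $|E|=V\ge V_0$ and put $E_i=S_i\cdots S_1E$. Each $S_i$ commutes with the
isometries of the other factors, so $E_r$ is invariant. By Theorem~\ref{T1},
\[
 P(E)\ge P(E_1)\ge\dots\ge P(E_r)\ge P(C_V).
\]
Hence $C_V$ is an isoperimetric region. If $E$ is one too, equality holds
throughout and $E_r=C_V$. By Lemma~\ref{equal} we can move $E$ by an isometry of
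$X_r$ so that $E_{r-1}=C_V$. Repeating this with $X_{r-1},\dots,X_1$ we arrive at
$E=C_V$.
\end{proof}

\end{document}
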